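\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{teoalpha}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{exa}[teo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\chr}{char}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}

\title{Decomposition of the diagonal, $R$-equivalence, and stable rationality of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
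We construct smooth projective unirational threefolds that admit a Chow decomposition of the diagonal and are not stably rational. Rationally connected varieties with these two properties were recently found in dimension four, and three is the smallest dimension in which they can occur over the complex numbers. Our examples exist over every algebraically closed field of characteristic different from two that is not algebraic over a finite field. Their integral Chow motives are sums of powers of the Lefschetz motive, and yet they are neither retract rational nor $\mathbb A^1$-connected. They are conic bundles over Halphen surfaces of odd index. The decomposition of the diagonal comes from the Jacobian fibration, and the obstruction to stable rationality comes from specializing $R$-equivalence as the discriminant approaches the multiple fiber.
\end{abstract}

\maketitle

\section*{Introduction}

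The subject of this paper is the gap between stable rationality of a threefold and the existence of a decomposition of its diagonal. For a smooth projective variety $X$ over an algebraically closed field $k$, each of the following conditions implies the next:
\begin{enumerate}
\item $X$ is stably rational;
\item $X$ is retract rational;
\item $X$ is universally $R$-trivial, \emph{i.e.}, for every field $F\supseteq k$, any two points of $X(F)$ are joined by a chain of morphisms $\PP^1_F\to X_F$;
\item $X$ is universally $\CH_0$-trivial, or equivalently \cite{BS}, the diagonal admits a strict Chow decomposition;
\item the diagonal admits a strict cohomological decomposition.
\end{enumerate}
Artin and Mumford \cite{AM} found unirational threefolds with torsion in their cohomology, for which (5) therefore fails. Voisin \cite{V15} and Colliot-Th\'el\`ene--Pirutka \cite{CTP} turned (4) into a very effective test by specializing it. For rationally connected complex threefolds, Voisin \cite{V17} characterized (5) in terms of torsion in cohomology, universal codimension-$2$ cycles, and the minimal class of the intermediate Jacobian. Achter, Casalaina-Martin and Vial \cite{ACMV} carried these obstructions over to positive characteristic, and Engel, de Gaay Fortman and Schreieder \cite{EGFS} used the last of them to show that very general cubic threefolds are not stably rational.

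One would like to know whether this theory is complete, that is, whether a rationally connected variety satisfying (4) is stably rational; see \cite[Question~11.1]{Sch21} and \cite[Questions~1.1, 1.2]{FL}. (Without rational connectedness, Barlow surfaces satisfy (4) but not (3); see \cite{Asok}.) There has been progress very recently. Ottem \cite{Ottem} showed that (5) does not imply (4) for complex quartic double solids with ten nodes. Fiammengo and L\"uders \cite[Thm.~1.3]{FL} then constructed a unirational complex \emph{fourfold} satisfying (4) but not (3), using tensor differential forms on its reduction to characteristic $2$. They also report an independent example of Ottem, based on coprime unirational parameterizations and the motivic volume. To our knowledge, the question has remained open for threefolds. We answer it here:

\begin{teoalpha}[Stably irrational threefolds with a decomposition of the diagonal]\label{T:main}
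Let $k$ be an algebraically closed field with $\chr(k)\ne2$ that is not algebraic over a finite field. There is a smooth projective threefold $X$ over $k$ with the following properties.
\begin{enumerate}
\item[(A)] There is a dominant rational map $\PP^3\dashrightarrow X$ of degree $2$.
\item[(B)] $X$ is universally $\CH_0$-trivial, and its Chow motive with $\ZZ$-coefficients is
\begin{equation}\label{E:motive}
\mathfrak h(X)\cong \mathbf 1\oplus\LL^{\oplus 11}\oplus(\LL^{2})^{\oplus 11}\oplus\LL^{3}.
\end{equation}
\item[(C)] $X$ is not stably rational. Moreover, $X$ is neither retract rational nor $\mathbb A^1$-connected, and every dominant rational map $\PP^3\dashrightarrow X$ has even degree.
\end{enumerate}
\end{teoalpha}

Theorem \ref{T:main} is proven in \S\ref{S:dihedral}. The dimension is optimal, since separably rationally connected surfaces are rational. By (B), the threefold $X$ has the same integral motive as the blow-up of $\PP^3$ at ten points. It thus satisfies all of the conditions in \cite[Thm.~2]{ACMV}, and no invariant of integral Chow motives distinguishes it from a rational variety. The examples can be written down. Put $g=1-t^3$, and let $\nu\in\mathbb C$ be transcendental or a sufficiently large prime number. Then one may take for $X$ a suitable smooth projective model of the complex hypersurface
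\begin{equation}\label{E:explicit}
z_1^2-(1-t)z_2^2=t^3(x^2-g)^3+\nu g\,(x^3-3x^2+3gx-g)^2
\end{equation}
in $\mathbb A^4$ (Example \ref{X:explicit}).

\medskip
These threefolds belong to a larger class. Let $f:S\to\PP^1$ be a Halphen surface of index $m$, \emph{i.e.}, a relatively minimal rational elliptic surface with a multiple fiber $f^*(0)=mB$. Choose a smooth fiber $S_\lambda$ and a nonzero class $\eta\in H^1(S_\lambda,\ZZ/2)$, and let $X(S,\lambda,\eta)\to S$ be a standard conic bundle with discriminant $S_\lambda$ and discriminant double cover $\eta$ (Definition \ref{D:X}). Conic bundles with elliptic discriminant go back to Sarkisov \cite{Sar}, who used them to produce irrational threefolds with $H^3=0$. Over $\mathbb C$, the irrationality of $X(S,\lambda,\eta)$ for $m\geq 2$ follows from Shokurov's conjecture, proven in \cite{CKPZ}. For odd $m$ we show:

\begin{teoalpha}[Chow decomposition of the diagonal]\label{T:dec}
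Let $k$ be an algebraically closed field, and let $S$ be a Halphen surface over $k$ of odd index $m\ge3$, with $\chr(k)\nmid 2m$. For all $\lambda$ and $\eta$, the threefold $X(S,\lambda,\eta)$ is universally $\CH_0$-trivial, and its integral Chow motive is given by \eqref{E:motive}.
\end{teoalpha}

Theorem \ref{T:dec} is proven in \S\ref{S:dec}. The Jacobian fibration $J$ of $S$ carries a rational conic bundle, and $X=X(S,\lambda,\eta)$ is its pull-back along a rational map $S\dashrightarrow J$ of degree $m^2$. This gives a rational map $X\dashrightarrow\PP^3$. The key point is that its fiber through the generic point $\delta$ of $X$ is rationally equivalent to $m^2\delta$. Thus $m^2\delta$ is a constant class, and so is $2\delta$, because $X$ is a conic bundle over a rational surface.

\begin{teoalpha}[Failure of $R$-triviality]\label{T:R}
In the setting of Theorem \ref{T:dec}, assume that $S$ has good reduction over a discrete valuation ring $R\subseteq k$ (Definition \ref{D:good}), and that $\lambda$ lies in the maximal ideal of $R$. Let $X=X(S,\lambda,\eta)$, and let $F/k(X)$ be a finite extension of odd degree. Then the generic point $\delta\in X(F)$ is not $R$-equivalent to a point of $X(k)$. In particular, $X$ satisfies (C) of Theorem \ref{T:main}.

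If $B$ is smooth, such a ring $R$ exists for every $\lambda\in k$ that is transcendental over an algebraically closed field of definition of $(S,f)$. It exists for infinitely many $\lambda$ as soon as $k$ is not algebraic over a finite field.
\end{teoalpha}

Theorem \ref{T:R} is proven in \S\ref{S:spec}, using a general criterion for conic bundles (Theorem \ref{T:criterion}). As $\lambda$ tends to $0$, the $m$ branches of the discriminant near $B$ collide, and a Ch\^atelet surface $z_1^2-az_2^2=cv^m-1$ over the field $k(B)$ appears in the limit. After a finite extension of $k(B)$, this surface has nonconstant Brauer classes. The elliptic curve $B$ contains no rational curves, so a chain of rational curves in this part of the limit stays over a single point of $B$. The Brauer classes therefore obstruct $R$-equivalence, although by Theorem \ref{T:dec} they cannot obstruct rational equivalence.

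Several ingredients here are well known. The Brauer classes on Ch\^atelet surfaces are classical (see \cite{CTSSD}), as is the specialization of $R$-equivalence \cite{Kol}, which has been used against retract rationality in \cite{CTP,FL}. The use of a class that vanishes on the boundary follows an idea of Schreieder \cite{Sch19}, and non-rational strata of a degeneration also drive the method of Nicaise--Shinder \cite{NS}. The new points are the choice of the threefolds, the decomposition of their diagonal, and the evaluation of a Brauer class over a single point of $B$. Our arguments do not cover characteristic $2$, and they do not decide stable rationality over $\overline{\mathbb F}_p$.

\subsection*{Outline}
Part \ref{P:dec} constructs the conic bundles and proves Theorem \ref{T:dec}. Part \ref{P:R} establishes the obstruction to $R$-equivalence and deduces Theorem \ref{T:R}. In Part \ref{P:ex} we exhibit unirational members of the class and prove Theorem \ref{T:main}.

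\subsection*{Conventions}
Throughout, $2$ is invertible on all schemes, and $k$ is an algebraically closed field. Brauer groups are written additively, and $(a,b)$ is the class of a quaternion algebra. The conic of this class is $z_0^2=az_1^2+bz_2^2$; up to isomorphism it depends only on the class. We write $\mathbf 1$ for the unit motive and $\LL$ for the Lefschetz motive.

\part{Halphen surfaces and decomposition of the diagonal}\label{P:dec}

\section{Preliminaries on Brauer classes and Halphen surfaces}

\subsection{Residues}\label{SS:Br}
We use the following standard facts about $2$-torsion Brauer classes, for which we refer to \cite{CTS}.
\begin{itemize}
\item Let $A$ be a discrete valuation ring with residue field $\kappa$. A class over the fraction field has a residue in $\kappa^*/\kappa^{*2}$. The residue is trivial exactly when the class lies in $\Br(A)$. The class is then called \emph{unramified}, and it has a specialization in $\Br(\kappa)$. If $a$ is a unit, the residue of $(a,b)$ is $\bar a^{\operatorname{ord}(b)}$. Under an extension of discrete valuation rings, residues are multiplied by the ramification index. If $A$ is complete, specialization is an isomorphism.
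\item (Purity) If $T$ is regular and integral of dimension at most $2$, then $\Br(T)[2]$ is the group of $2$-torsion classes over the function field that are unramified along every prime divisor.
\item For a field $F$ we have $\Br(\mathbb A^1_F)[2]=\Br(\PP^1_F)[2]=\Br(F)[2]$. The Brauer group vanishes for the function field of a curve over $k$ (Tsen), and for a smooth projective rational surface over $k$.
\item (Witt) If $Q$ is the conic of $\alpha\in\Br(F)$, then the kernel of $\Br(F)\to\Br(F(Q))$ is $\{0,\alpha\}$.
\end{itemize}

\begin{lem}\label{L:local}
Let $(A,\mathfrak m)$ be a regular local ring of dimension $2$, and let $h\in\mathfrak m\smallsetminus\mathfrak m^2$. Let $\alpha$ be a $2$-torsion class over the fraction field that is unramified at every height one prime other than $(h)$, and whose residue at $(h)$ is the class of a unit $e\in A^*$. Then $\alpha-(e,h)\in\Br(A)$.
\end{lem}

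\begin{proof}
The difference has no residues, so purity applies.
\end{proof}

\subsection{Halphen surfaces}\label{SS:Halphen}
A \emph{Halphen surface of index $m\geq 2$} is a smooth projective rational surface $S$ over $k$, together with a relatively minimal elliptic fibration $f:S\to\PP^1$ that has a fiber $mB$ of multiplicity $m$. We fix a coordinate $s$ on $\PP^1$ for which this fiber lies over $0$. \emph{In Part \ref{P:dec}, the index $m$ is odd and invertible in $k$.}

We recall the following from \cite[Ch.~V, \S6]{CoD} and \cite[\S2]{CaD}. The surface $S$ is a blow-up of $\PP^2$ at nine points, possibly infinitely near, and $K_S\sim-B$. The Jacobian fibration $J\to\PP^1$ is again a rational surface, and so it is obtained by resolving the base points of a pencil of plane cubics.

A $(-1)$-curve $D\subseteq S$ has degree $m$ on the fibers of $f$. Let $U\subseteq\PP^1$ be the open set over which $f$ is smooth. Then $S_U$ is a torsor under $J_U=\Pic^0_{S_U/U}$, and we have a $U$-morphism
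\begin{equation}\label{E:psi}
\psi:S_U\longrightarrow J_U,\quad p\longmapsto[mp-D],\qquad\text{with}\quad \psi(p+q)=\psi(p)+mq\ \text{ for } q\in J_U.
\end{equation}
In particular, $\psi$ is finite \'etale of degree $m^2$. Fix $\lambda\in U(k)$. As $m$ is odd, $\psi^*:H^1(J_\lambda,\ZZ/2)\to H^1(S_\lambda,\ZZ/2)$ is an isomorphism.

\begin{lem}\label{L:cubic}
Let $\eta_J\in H^1(J_\lambda,\ZZ/2)$ be nonzero. There is a quaternion class $\alpha_J\in\Br(k(J))$ that is ramified only along $J_\lambda$, with residue $\eta_J$. The function field of its conic is purely transcendental over $k$.
\end{lem}

\begin{proof}
The morphism $J\to\PP^2$ identifies $J_\lambda$ with a smooth cubic. Choose affine coordinates in which this cubic is $y^2=g(x)$, with $g$ monic of degree $3$ and $g(0)=0$, and in which $\eta_J$ is the class of $x$. Set
$$\alpha_J=(x,\,y^2-g(x)).$$
The residue along the cubic is $\eta_J$. Along the line $x=0$ it is the class of $y^2$, and along the line at infinity it is the class of $\pm(y^2-g(x))/x^3$, which restricts to a constant. Both of these are trivial. An exceptional curve of $J\to\PP^2$ lies over a point $P$ of the cubic. Since $\eta_J$ is \'etale, Lemma \ref{L:local} applies to $\cO_{\PP^2,P}$. It shows that the residue along the exceptional curve is a power of a constant $e(P)\in k^*$, and is therefore trivial.

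Finally, the conic has the affine equation $z_1^2-xz_2^2=y^2-g(x)$. Rewriting this as $(z_1-y)(z_1+y)=xz_2^2-g(x)$, we see that its function field is $k(x,z_2,z_1-y)$.
\end{proof}

\begin{pro}\label{P:alpha}
Let $\eta\in H^1(S_\lambda,\ZZ/2)$ be nonzero. There is a unique class $\alpha\in\Br(k(S))[2]$ that is ramified only along $S_\lambda$, with residue $\eta$. It is the quaternion class $\psi^*\alpha_J$, where $\psi^*\eta_J=\eta$.
\end{pro}

\begin{proof}
Uniqueness follows from purity, since $\Br(S)=0$. Also by purity, $\alpha_J\in\Br(J\smallsetminus J_\lambda)$. The rational map $\psi:S\dashrightarrow J$ is defined at the generic point of every prime divisor, and it commutes with the fibrations. So it sends the generic point of any prime divisor other than $S_\lambda$ into $J\smallsetminus J_\lambda$, and $\psi^*\alpha_J$ is unramified there. Along $S_\lambda$ the map $\psi$ is \'etale, so the residue is $\psi^*\eta_J$.
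\end{proof}

\begin{dfn}[The threefold $X(S,\lambda,\eta)$]\label{D:X}
The ramification curve of $\alpha$ is smooth. By \cite[\S4, Thm.~2]{AM}, a maximal order in the quaternion algebra of $\alpha$ therefore determines a smooth projective threefold $X$ and a flat morphism $\pi:X\to S$ with the following properties. The generic fiber of $\pi$ is the conic of $\alpha$, the fibers over $S\smallsetminus S_\lambda$ are smooth conics, and the fibers over $S_\lambda$ are pairs of distinct lines, permuted according to $\eta$. We write $X(S,\lambda,\eta)$ for any such threefold.
\end{dfn}

\section{Chow decomposition of the diagonal and the proof of Theorem \ref{T:dec}}\label{S:dec}

Let $X=X(S,\lambda,\eta)$ and $F=k(X)$, and let $\delta\in X(F)$ be the generic point. We call a class in $\CH_0(X_F)$ \emph{constant} if it comes from $\CH_0(X)$.

Let $Y$, $C$ and $E$ be the generic fibers of $X$, $S$ and $J$ over $\PP^1$. They are varieties over $k(s)\subseteq F$, and we write $Y_F$, $C_F$, $E_F$ for their base changes along this inclusion. Thus $Y_F$ is the fiber of $X_F\to\PP^1_F$ that contains $\delta$, and $\pi:Y_F\to C_F$ is a smooth conic bundle. We have $\alpha\in\Br(C)$ and $\alpha_J\in\Br(E)$. Put $p=\pi(\delta)\in C(F)$, and consider the isomorphism
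$$\iota:E_F\longrightarrow C_F,\qquad q\longmapsto p+q.$$

\subsection{Translating the Brauer class}

\begin{lem}\label{L:translate}
We have $\iota^*\alpha=\alpha_J$ in $\Br(E_F)$.
\end{lem}

\begin{proof}
A smooth projective curve over a separably closed field has trivial Brauer group. The Hochschild--Serre spectral sequence therefore gives an exact sequence
$$0\longrightarrow\Br(F)\longrightarrow\Br(E_F)\longrightarrow H^1(F,\Pic(E_{F^{\rm sep}}))=H^1(F,\Pic^0(E_{F^{\rm sep}})),$$
which is functorial for $F$-morphisms $E_F\to E_F$. By \eqref{E:psi}, the class $\iota^*\alpha$ is the pull-back of $\alpha_J$ under $q\mapsto\psi(p)+mq$. This morphism acts on $\Pic^0$ as multiplication by $m$. Since $m$ is odd and $2\alpha_J=0$, the difference $\iota^*\alpha-\alpha_J$ lies in $\Br(F)$.

We evaluate at the origin. The value of $\iota^*\alpha$ is $\alpha(p)$, which vanishes because the conic over $p$ has the $F$-point $\delta$. The value of $\alpha_J$ comes from $\Br(k(s))=0$.
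\end{proof}

\begin{lem}\label{L:cycles}
Let $z$ be a zero-cycle on $Y_F$ such that $\pi_*z=\iota_*\big([E[m]]-m^2[0]\big)$ as cycles on $C_F$. Then $z$ is rationally equivalent to zero on $Y_F$.
\end{lem}

\begin{proof}
The geometric points of $E[m]$ add up to zero, so $[E[m]]-m^2[0]$ is the divisor of a function $h\in k(J)^*$. Let $A$ be the quaternion division algebra over $k(J)$ with class $\alpha_J$. The field $k(J)$ is $C_2$, so the five-dimensional quadratic form $\operatorname{Nrd}_A\perp\langle-h\rangle$ is isotropic. Hence $h$ is a reduced norm from $A$. That is, $h=N_{M/k(J)}(h')$ for some quadratic subfield $M\subseteq A$ and some $h'\in M^*$.

Identify $C_F$ with $E_F$ via $\iota$, and let $C'$ be the normalization of $C_F$ in the \'etale algebra $M\otimes_{k(J)}F(E)$. The field $M$ splits $\alpha_J$, so by Lemma \ref{L:translate} this algebra splits $\alpha$. Therefore $C'\to C_F$ lifts to a morphism $j:C'\to Y_F$. The cycle $z'=j_*\operatorname{div}(h')$ is rationally equivalent to zero, and $\pi_*z'=\operatorname{div}(h)=\pi_*z$.

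It follows that $z-z'$ is a sum of cycles of degree zero, each supported on the fiber of $\pi$ over a closed point of $C_F$. These fibers are smooth conics, and on a smooth conic every divisor of degree zero is principal.
\end{proof}

\subsection{The class of the generic point}

\begin{pro}\label{P:decomp}
The class $[\delta]\in\CH_0(X_F)$ is constant. Consequently, $X$ is universally $\CH_0$-trivial.
\end{pro}

\begin{proof}
We first show that $2[\delta]$ is constant. The fiber of $X_F\to S_F$ over $p$ is isomorphic to $\PP^1_F$, and $-K_X$ has degree $2$ on it. So $2[\delta]=-K_X\cdot\pi^*[p]$. The class $[p]\in\CH_0(S_F)$ is constant because $S$ is rational, and the claim follows.

Next we show that $m^2[\delta]$ is constant. Let $F_J$ be the function field of the conic of $\alpha_J$. Since $\alpha=\psi^*\alpha_J$, we have $F=k(S)\otimes_{k(J)}F_J$. By Lemma \ref{L:cubic}, the inclusion $F_J\subseteq F$ defines a dominant rational map $\Psi:X\dashrightarrow\PP^3$. Let $\Gamma\subseteq X\times\PP^3$ be the closure of its graph. This correspondence induces a homomorphism
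$$\Gamma^*:\CH_0(\PP^3_F)\longrightarrow\CH_0(X_F),$$
whose image consists of constant classes. The projection $\Gamma\to\PP^3$ is finite and flat over a dense open subset, and $\Psi(\delta)$ lies over the generic point of $\PP^3$. Hence $\Gamma^*[\Psi(\delta)]$ is the class of the fiber
$$W=\Spec(F\otimes_{F_J}F)\subseteq X_F,$$
and $[W]$ is constant. As $s\in F_J$, we have $W\subseteq Y_F$. As $F\otimes_{F_J}F=k(S)\otimes_{k(J)}F$, the morphism $\pi$ maps $W$ isomorphically onto $\psi^{-1}(\psi(p))=\iota(E[m])$. Lemma \ref{L:cycles} therefore applies to $[W]-m^2[\delta]$, and gives $m^2[\delta]=[W]$ in $\CH_0(X_F)$.

Since $m$ is odd, we conclude that $[\delta]=z_F$ for some $z\in\CH_0(X)$. By the localization sequence, $\Delta_X-X\times z$ is then rationally equivalent to a cycle supported on $D\times X$ for some divisor $D$. This is a strict Chow decomposition of the diagonal. Letting it act on zero-cycles gives $\CH_0(X_L)=\ZZ z$ for every field $L\supseteq k$.
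\end{proof}

\subsection{The integral motive}

\begin{lem}\label{L:betti}
The odd Betti numbers of $X$ vanish, and $b_2(X)=b_4(X)=11$.
\end{lem}

\begin{proof}
Let $\ell\ne\chr(k)$ be a prime. We have $\pi_*\QQ_\ell=\QQ_\ell$ and $R^1\pi_*\QQ_\ell=0$. The trace map $R^2\pi_*\QQ_\ell(1)\to\QQ_\ell$ is surjective, and its kernel is the rank one local system on $S_\lambda$ with monodromy $\eta$. A nontrivial local system of this kind on a curve of genus one has no cohomology. The Leray spectral sequence thus gives $b_i(X)=b_i(S)+b_{i-2}(S)$, and $b_2(S)=10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dec}]
By Proposition \ref{P:decomp}, only \eqref{E:motive} remains to be shown. We use \cite[Thm.~4.2]{ACMV} with integral coefficients. It states that the motive of a universally $\CH_0$-trivial smooth projective threefold over $k$ is $\mathbf 1\oplus(N\otimes\LL)\oplus\LL^3$, where $N$ is a direct summand of the motive of a smooth projective curve $T$, possibly disconnected.

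Let $e$ be the idempotent defining $N$, and write $\mathfrak h(T)=\mathbf 1^{\oplus r}\oplus\mathfrak h^1(T)\oplus\LL^{\oplus r}$. The ring $\operatorname{End}\mathfrak h(T)=\CH^1(T\times T)$ is the direct sum of the subring of block diagonal endomorphisms,
$$M_r(\ZZ)\times\operatorname{End}(\operatorname{Jac}T)\times M_r(\ZZ),$$
and the nilpotent ideal $\Pic^0(T\times T)$. Idempotents that agree modulo a nilpotent ideal are conjugate, so we may assume that $e=(e_0,e_1,e_2)$ is block diagonal. By Lemma \ref{L:betti}, $e_1$ acts as zero on $H^1(T,\QQ_\ell)$, and hence $e_1=0$. The images of $e_0$ and $e_2$ in $\ZZ^r$ are free direct summands. Thus $N\cong\mathbf 1^{\oplus a}\oplus\LL^{\oplus b}$, and $a=b=11$ by Lemma \ref{L:betti}.
\end{proof}

\part{Specialization and $R$-equivalence}\label{P:R}

\section{An obstruction to $R$-equivalence on conic bundles}\label{S:crit}

In this section $R$ is a discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. Let $\cS$ be an integral, flat, projective $R$-scheme whose generic fiber $S$ is a geometrically integral surface. Let $\alpha\in\Br(K(S))$ be a quaternion class, and let $X$ be a projective $K$-variety with a morphism to $S$ whose generic fiber is the conic $Q$ of $\alpha$.

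\begin{teo}[Ch\^atelet surfaces over a non-rational curve]\label{T:criterion}
Assume the following.
\begin{enumerate}
\item[(a)] The special fiber of $\cS$ is the union of two closed subschemes $Z$ and $Z'$, where $\rho:Z\to B$ is a $\PP^1$-bundle over a smooth projective curve of positive genus, and $Z\cap Z'$ is contained in a section $Z_\infty$ of $\rho$. The scheme $\cS$ is smooth over $R$ at the generic point of $Z$.
\item[(b)] The class $\alpha$ is unramified along $Z$, with specialization
$$\bar\alpha=(a,\,cv^m-1)\in\Br(k(Z)).$$
Here $v$ is a coordinate on the generic fiber of $\rho$ with its pole on $Z_\infty$, the integer $m\geq3$ is invertible in $k$, and $a,c\in k(B)^*$.
\item[(c)] The element $a$ is not a square in $k(B)(\theta)$, where $\theta^m=c$.
\end{enumerate}
Then for every finite extension $F/K(X)$ of odd degree, the generic point $\delta\in X(F)$ is not $R$-equivalent to a point of $X(K)$.
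\end{teo}

\subsection{Two lemmas on rational curves}
Fix a primitive $m$-th root of unity $\zeta\in k$. Given a field $\kappa\supseteq k$ and an element $a\in\kappa^*$, define $\varphi:\PP^1(\kappa)\to\Br(\kappa)$ by
\begin{equation}\label{E:phi}
\varphi(x)=\Big(a,\frac{x-1}{x-\zeta}\Big)\quad\text{for }x\notin\{1,\zeta,\infty\},\qquad\varphi(1)=\varphi(\zeta)=\varphi(\infty)=0.
\end{equation}

\begin{lem}\label{L:constant}
Let $x\in\kappa(\tau)$ be a nonconstant rational function such that $(a,x^m-1)=0$ in $\Br(\kappa(\tau))$. Then $\tau\mapsto\varphi(x(\tau))$ is constant on $\PP^1(\kappa)$.
\end{lem}

\begin{proof}
By the hypothesis, one class $\beta\in\Br(\kappa(\tau))$ has the three expressions
$$\beta=\Big(a,\frac{x-1}{x-\zeta}\Big)=\Big(a,\frac{x-1}{(x-\zeta)(x^m-1)}\Big)=\Big(a,\frac{(x-1)(x^m-1)}{x-\zeta}\Big).$$
The second entry of the first symbol is a unit wherever $x\notin\{1,\zeta\}$. That of the second symbol is a unit where $x=1$, and that of the third is a unit where $x=\zeta$. So $\beta$ is unramified on $\PP^1_\kappa$, and hence comes from $\Br(\kappa)$. The values of these three units at $x=\infty$, $1$ and $\zeta$, respectively, lie in $k^*$ and are therefore squares. Thus the value of $\beta$ at any $\tau\in\PP^1(\kappa)$ is $\varphi(x(\tau))$.
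\end{proof}

The next lemma is the usual basis for specializing $R$-equivalence; see \cite{Kol} and \cite[Lem.~2.8]{FL}.

\begin{lem}\label{L:chain}
Let $\cO$ be a discrete valuation ring with residue field $\kappa$, and let $\mathcal P\to\PP^1_{\cO}$ be a composition of blow-ups at closed points of the special fiber. Any two $\kappa$-points of the special fiber of $\mathcal P$ are the ends of a finite sequence of $\kappa$-points in which consecutive points lie on a common reduced irreducible component isomorphic to $\PP^1_\kappa$.
\end{lem}

\begin{proof}
We argue by induction on the number of blow-ups. The strict transform of a component isomorphic to $\PP^1_\kappa$ is again isomorphic to $\PP^1_\kappa$. If two distinct $\kappa$-points of a blow-up have the same image, then the center is a $\kappa$-point, and both lie on the exceptional curve, which is isomorphic to $\PP^1_\kappa$. So we may lift a sequence to the blow-up, inserting the exceptional curve where needed.
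\end{proof}

\subsection{Proof of Theorem \ref{T:criterion}}
We construct an extension $L/F$ and a map $\Phi$ on $X(L)$ that is constant on $R$-equivalence classes and separates $\delta$ from $X(K)$.

\smallskip\noindent\emph{Step 1: the field $L$.}
Put $k_1=k(B)(\theta)$. Complete $K(S)$ along $Z$, and let $L_1$ be the unramified extension of the completion with residue field $k_1(v)$. By (b), we have $\alpha=(\tilde a,\tilde b)$ over $L_1$, where $\tilde a$ and $\tilde b$ are units lifting $a$ and $cv^m-1$. So $Q_{L_1}$ has a smooth model whose special fiber is the conic $\bar Q$ of $\bar\alpha$. This special fiber defines a discrete valuation on $L_1(Q)$. Let $L_0\supseteq K(X)$ be the completion; its residue field is $\kappa_0=k_1(v)(\bar Q)$.

The Artinian $L_0$-algebra $F\otimes_{K(X)}L_0$ has odd dimension, so one of its residue fields $L$ has odd degree over $L_0$. This is a complete discretely valued field containing $F$. Let $\cO$ be its valuation ring and $\kappa$ its residue field. Then $[\kappa:\kappa_0]$ divides $[L:L_0]$, and so is odd.

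\smallskip\noindent\emph{Step 2: the map $\Phi$.}
Let $b\in B(\kappa)$ be the point given by the inclusion $k(B)\subseteq\kappa$. We identify the fiber $Z_b$ of $\rho$ over $b$ with $\PP^1_\kappa$ using the coordinate $x=\theta v$. Thus \eqref{E:phi} defines $\varphi$ on $Z_b(\kappa)$. We extend $\varphi$ by zero to all the other $\kappa$-points of the special fiber of $\cS$. By (a), and since $\varphi(\infty)=0$, the function $\varphi$ vanishes on $Z'(\kappa)$. Define $\Phi$ as the composition
$$\Phi:X(L)\longrightarrow S(L)=\cS(\cO)\longrightarrow\cS(\kappa)\stackrel{\varphi}{\longrightarrow}\Br(\kappa).$$

A point of $X(K)$ gives a $k$-point of the special fiber. Such a point does not lie over $b$, and so $\Phi$ vanishes on $X(K)$.

The point $\delta$ gives the point of $Z(\kappa)$ defined by the inclusion $k(Z)\subseteq\kappa$. So $\Phi(\delta)$ is the image in $\Br(\kappa)$ of
$$\beta=\Big(a,\frac{x-1}{x-\zeta}\Big)\in\Br(k_1(x)).$$
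By (c), the residue of $\beta$ at $x=1$ is nontrivial, so $\beta\ne0$. Since $m\geq3$, we have $\zeta^2\notin\{1,\zeta\}$. At $x=\zeta^2$ the class $\beta$ is unramified, whereas $\bar\alpha=(a,x^m-1)$ has residue $a$. So $\beta\neq\bar\alpha$. By Witt's theorem, $\beta$ is nonzero over $\kappa_0$, and it remains nonzero over the odd degree extension $\kappa$. Thus $\Phi(\delta)\ne0$.

\smallskip\noindent\emph{Step 3: invariance.}
It remains to show that $\Phi$ is constant on the $L$-points of any $K$-morphism $\PP^1_L\to X$. Let $\gamma:\PP^1_L\to S$ be the induced morphism. After finitely many blow-ups of $\PP^1_\cO$ at closed points of the special fiber, $\gamma$ extends to an $R$-morphism $\gamma:\mathcal P\to\cS$ \cite[Tag~0C5H]{Stacks}. Every $L$-point of $\PP^1_L$ extends to a section of $\mathcal P$. By Lemma \ref{L:chain}, it suffices to show that $\varphi\circ\gamma$ is constant on $D(\kappa)$, for every reduced component $D\cong\PP^1_\kappa$ of the special fiber of $\mathcal P$.

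If $\gamma(D)\subseteq Z'$, then $\varphi\circ\gamma$ vanishes on $D(\kappa)$. Otherwise $\gamma$ maps $D$ to $Z$. Since $B$ has positive genus, the induced morphism $D\to B_\kappa$ is constant. If its value is not $b$, then again $\varphi\circ\gamma$ vanishes on $D(\kappa)$. So we may assume that $\gamma$ induces a morphism $D\to Z_b$, and also that this morphism is nonconstant.

The generic point of $D$ then maps to the generic point of $Z$, and we obtain a local homomorphism of discrete valuation rings $\cO_{\cS,Z}\to\cO_{\mathcal P,D}$. It is injective, because it does not kill a uniformizer of $R$. So the generic point of $\PP^1_L$ maps to the generic point of $S$. As $\gamma$ lifts to $X$, the conic $Q$ has a point over $L(\PP^1)$. Therefore $\gamma^*\alpha$ vanishes in $\Br(L(\PP^1))$, and hence in the subgroup $\Br(\cO_{\mathcal P,D})$. Specializing, we find that $(a,x^m-1)=0$ in $\Br(\kappa(D))$. Lemma \ref{L:constant} completes the proof.\qed

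\begin{rem}[Rational equivalence]
The argument does not extend to zero-cycles. A curve of positive genus in the special fiber can dominate $B$, and so it need not stay over the point $b$. Theorem \ref{T:dec} shows that this limitation is real.
\end{rem}

\section{Specialization to the multiple fiber and the proof of Theorem \ref{T:R}}\label{S:spec}

\begin{dfn}[Good reduction]\label{D:good}
Let $R$ be a discrete valuation ring in which $2m$ is invertible, and which is contained in the ground field of a Halphen surface $S$ of index $m$. We say that $S$ has \emph{good reduction over $R$} if $f:S\to\PP^1$ is the base change of a morphism $f:\cS_0\to\PP^1_R$, where $\cS_0$ is smooth and projective over $R$, and $f^*(0)=m\mathcal B$ for a divisor $\mathcal B$ that is smooth over $R$.
\end{dfn}

\subsection{The limit of the Brauer class}

\begin{pro}\label{P:limit}
Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. Let $f:\cS_0\to\PP^1_R$ be as in Definition \ref{D:good}, with $m\geq3$ odd, and let $S$ be the generic fiber of $\cS_0$. Let $\lambda$ be a nonzero element of the maximal ideal of $R$. Let $\alpha\in\Br(K(S))$ be a quaternion class that is ramified on $S$ only along $S_\lambda$, and whose residue defines a nonzero class $\eta\in H^1(S_{\lambda,\bar K},\ZZ/2)$. Then, after a finite extension of $K$, there is a model $\cS$ of $S$ that satisfies (a), (b) and (c) of Theorem \ref{T:criterion}.
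\end{pro}

\begin{proof}
After a finite extension we have $\lambda=\varpi^m$. Let $B$ be the special fiber of $\mathcal B$; it is a smooth curve of genus one. Let $\cS$ be the blow-up of $\cS_0$ along the ideal generated by $\varpi$ and the ideal of $\mathcal B$. Its formation commutes with further finite extensions of $K$.

Let $u$ be a local equation of $\mathcal B$, so that $s=cu^m$ for a unit $c$. Locally, $\cS$ is the hypersurface $uT_0=\varpi T_1$ in $\cS_0\times\PP^1$. Its special fiber is the union of a $\PP^1$-bundle $Z\to B$, given by $u=0$, and a copy $Z'$ of the special fiber of $\cS_0$, given by $T_0=0$. The two meet in a section $Z_\infty$. In the chart $T_0\ne0$ we have $u=\varpi v$, with $v=T_1/T_0$. So $\cS$ is smooth over $R$ along $Z\smallsetminus Z_\infty$, and (a) holds.

Let $\mathcal D\subseteq\cS$ be the closure of $S_\lambda$. Its special fiber is contained in $Z$. In the two charts we have, respectively,
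$$s-\lambda=\varpi^m(cv^m-1)\qquad\text{and}\qquad s-\lambda=u^m\big(c-(T_0/T_1)^m\big).$$
The second equation shows that $\mathcal D$ does not meet $Z_\infty$. The first then shows that $\mathcal D$ is smooth over $R$, and that its special fiber $B'=\{cv^m=1\}$ is finite \'etale of degree $m$ over $B$. The curve $B'$ is connected, since $S_\lambda$ is geometrically connected. We obtain isomorphisms
$$H^1(B,\ZZ/2)\cong H^1(B',\ZZ/2)\cong H^1(\mathcal D,\ZZ/2)\cong H^1(S_{\lambda,\bar K},\ZZ/2).$$
The first holds because $B'\to B$ is a cover of odd degree between curves of genus one. The other two are given by smooth and proper base change. Let $\tilde\eta\in H^1(\mathcal D,\ZZ/2)$ correspond to $\eta$, and let $a\in k(B)^*$ represent the corresponding class on $B$. Then $a$ is not a square in $k(B')$.

From now on we take $u$, $v$ and $c$ at the generic point of $B$, and we also write $c$ for its image in $k(B)$. Then $k(B')=k(B)(c^{1/m})$, so (c) holds.

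After a finite extension of $K$, the residue of $\alpha$ along $S_\lambda$ is the restriction of $\tilde\eta$. After a further ramified quadratic extension, $\alpha$ is unramified along $Z$. Let $\bar\alpha\in\Br(k(Z))$ be its specialization. Let $D$ be a prime divisor of $Z\smallsetminus Z_\infty$, and consider the two-dimensional regular local ring $A=\cO_{\cS,D}$.

If $D\ne B'$, then $\alpha$ is unramified at every height one prime of $A$. So $\alpha\in\Br(A)$, and $\bar\alpha$ is unramified along $D$. If $D=B'$, choose a unit $e\in A^*$ that represents $\tilde\eta$ on $\mathcal D$. Lemma \ref{L:local} gives $\alpha-(e,cv^m-1)\in\Br(A)$. So the residue of $\bar\alpha$ along $B'$ is $\tilde\eta|_{B'}$, which is the class of $a$.

Hence $\bar\alpha-(a,cv^m-1)$ is unramified on the affine line over $k(B)$ with coordinate $v$. It therefore lies in $\Br(k(B))=0$, and (b) holds.
\end{proof}

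\subsection{Proof of Theorem \ref{T:R}}
Suppose that $\delta$ is $R$-equivalent to a point of $X(k)$ over an extension $F/k(X)$ of odd degree. The conic bundle, the class $\alpha$ and its ramification, the extension $F$, and the chain of rational curves all descend to a subfield $K_1\subseteq k$ that is finitely generated over the fraction field of $R$. There is a discrete valuation ring with fraction field $K_1$ that dominates $R$. It is in turn dominated by a complete discrete valuation ring with algebraically closed residue field. Let $K$ be the fraction field of the latter. By Proposition \ref{P:limit}, after enlarging $K$ we may assume that Theorem \ref{T:criterion} applies to $X_K$.

Let $F_1/K_1(X)$ be the descended extension. The algebra $F_1\otimes_{K_1(X)}K(X)$ has a residue field of odd degree over $K(X)$. Over that field, the generic point of $X_K$ is $R$-equivalent to a $K$-point. This contradicts Theorem \ref{T:criterion}, and proves the first assertion.

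We now deduce (C). Suppose that the generic fiber of a dominant rational map $h:\PP^N\dashrightarrow X$ has a closed point whose residue field $F$ has odd degree over $k(X)$. This gives a point of $\PP^N(F)$ at which $h$ is defined and takes the value $\delta$. The line joining it to a $k$-point in the domain of $h$ shows that $\delta$ is $R$-equivalent to a point of $X(k)$, which is impossible. So $X$ is not retract rational, and in particular not stably rational, and no dominant rational map $\PP^3\dashrightarrow X$ has odd degree. Moreover, if a smooth proper variety is $\mathbb A^1$-connected, then its points over any finitely generated separable extension of $k$ are all $R$-equivalent \cite[Thm.~2.4.3]{AsM}. So $X$ is not $\mathbb A^1$-connected.

Finally, assume that $B$ is smooth. If $(S,f)$ is defined over an algebraically closed subfield $k_0$ and $\lambda\notin k_0$, we take $R=k_0[\lambda]_{(\lambda)}$. In general, $S$, $f$ and $B$ spread out over a finitely generated regular subring $A\subseteq k$ containing $1/2m$, with $S$ and $B$ smooth and projective over $A$. If $k$ is not algebraic over a finite field, we may arrange that $\dim A\geq1$. We then take for $R$ the localization of $A$ at a height one prime. Its maximal ideal is infinite, and all but finitely many fibers of $f$ are smooth.\qed

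\part{Unirational examples}\label{P:ex}

\section{Dihedral quotients and the proof of Theorem \ref{T:main}}\label{S:dihedral}

Let $m\geq3$ be odd and invertible in $k$, and let $\zeta\in k$ be a primitive $m$-th root of unity. Let $E$ be an elliptic curve over $k$, and let $\epsilon\in E(k)$ be a point of order $m$. The dihedral group $G$ of order $2m$ acts on $E\times\PP^1$ through
$$(q,u)\longmapsto(q+\epsilon,\zeta u)\qquad\text{and}\qquad(q,u)\longmapsto(-q,u^{-1}).$$
Write $B=E/\langle\epsilon\rangle$ in the form $w^2=g(t)$, with $g$ a cubic polynomial, and let $e$ be a root of $g$. The group $G$ acts faithfully on both factors. The two quotients are projective lines, with coordinates $t$ and $\sigma=u^m+u^{-m}$, respectively.

\begin{lem}\label{L:dihedral}
The relatively minimal model $S$ of the fibration $s=1/\sigma:(E\times\PP^1)/G\to\PP^1$ is a Halphen surface of index $m$, with smooth multiple fiber $B$. Its fibers over $\sigma\ne\pm2,\infty$ are isomorphic to $E$. Moreover, $k(S)=k(t,x)$ for some function $x$.
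\end{lem}

\begin{proof}
The generic fiber of the projection to the $t$-line is a form of $\PP^1$ over $k(t)$. It is split by Tsen's theorem, so $k(S)=k(t,x)$ and $S$ is rational. The group $G$ acts freely on the preimage of $\{\sigma\ne\pm2\}$. So the quotient is smooth over this open set, with fibers isomorphic to $E$ for $\sigma\ne\infty$. The stabilizer of the curve $E\times\{0\}$ is the cyclic group of order $m$, and $s=u^m/(1+u^{2m})$. Hence the fiber over $s=0$ is $mB$.
\end{proof}

\begin{pro}\label{P:unirational}
Let $\mu\in k\smallsetminus\{\pm2\}$ and $\lambda=1/\mu$. Let $\eta$ be the class of $t-e$ on $S_\lambda\cong E$. Then $\eta$ is a nonzero element of $H^1(S_\lambda,\ZZ/2)$, and the class of Proposition \ref{P:alpha} is
\begin{equation}\label{E:symbol}
\alpha=\big(t-e,\,(\sigma-\mu)(\sigma-2)\big)=\big(t-e,\,(\sigma-\mu)(\sigma+2)\big).
\end{equation}
In particular, there is a dominant rational map $\PP^3\dashrightarrow X(S,\lambda,\eta)$ of degree $2$.
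\end{pro}

\begin{proof}
The function $t-e$ defines a connected \'etale double cover of $B$. This cover remains connected over $E$, as $m$ is odd, and so $\eta\ne0$. The function $(u^m-u^{-m})w$ is $G$-invariant, so $(\sigma^2-4)g(t)$ is a square in $k(S)$. Therefore $(t-e,\sigma^2-4)=(t-e,g(t))$, and this class vanishes because it comes from $\Br(k(t))=0$. So the two symbols in \eqref{E:symbol} agree.

We compute their residues along a prime divisor $D\subseteq S$. If $D$ dominates the $\sigma$-line, then every nonzero function of $\sigma$ is a unit along $D$. So $g(t)$ has even order along $D$, and hence so does $t-e$. The residue is then trivial. If $D$ lies over a point $\sigma_0\ne\mu$, then one of the two functions $(\sigma-\mu)(\sigma\pm2)$ has even order at $\sigma_0$. It is a square in the completion of $k(\sigma)$ at $\sigma_0$, and again the residue is trivial. Along $S_\lambda$ the residue is $\eta$. The uniqueness in Proposition \ref{P:alpha} now gives \eqref{E:symbol}.

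The conic of $\alpha$ has a point over $k(S)(\sqrt{t-e})=k(\sqrt{t-e},x)$. So the quadratic extension $k(X)(\sqrt{t-e})$ of $k(X)$ is purely transcendental over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $m=3$ if $\chr(k)\ne3$, and $m=5$ otherwise. Let $S$ be as in Lemma \ref{L:dihedral}. By Theorem \ref{T:R}, there is a $\lambda\ne\pm1/2$ such that $X(S,\lambda,\eta)$ satisfies (C) for every $\eta$. Choose $\eta$ as in Proposition \ref{P:unirational}. Then (A) holds by that proposition, and (B) holds by Theorem \ref{T:dec}.
\end{proof}

\begin{exa}[The equation \eqref{E:explicit}]\label{X:explicit}
Let $k=\mathbb C$ and $m=3$. Let $E$ be the cubic $y_1^3+y_2^3=2$, on which $G$ acts by $(y_1,y_2)\mapsto(\zeta y_1,\zeta^{-1}y_2)$ and $(y_1,y_2)\mapsto(y_2,y_1)$. With $t=y_1y_2$ and $w=y_1^3-1=1-y_2^3$, the curve $B$ is $w^2=g=1-t^3$. We take $e=1$. The relation
$$u=\frac{y_2}{y_1}\cdot\frac{x+w}{x-w}$$
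defines a $G$-invariant function $x$, and $k(S)=k(t,x)$. Write $(1-w)(x+w)^3=P_0-wP_1$ with $P_0,P_1\in k[t,x]$, so that $P_1=x^3-3x^2+3gx-g$. Then $u^3=(P_0-wP_1)/(P_0+wP_1)$. Setting $N=P_0^2-gP_1^2=t^3(x^2-g)^3$, we find
$$\sigma+2=\frac{4P_0^2}{N},\qquad\sigma-\mu=\frac{(2-\mu)N+4gP_1^2}{N}.$$
So \eqref{E:symbol} becomes $\alpha=(1-t,\,N+\nu gP_1^2)$ with $\nu=4/(2-\mu)$, and its conic is \eqref{E:explicit}. Here $\lambda=\nu/(2\nu-4)$. The surface $S$ is defined over a number field, so it has good reduction at all but finitely many primes. Thus Theorems \ref{T:dec} and \ref{T:R} both apply when $\nu$ is transcendental, and also when $\nu$ is a sufficiently large prime number.
\end{exa}

\end{document}
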